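\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Conservation laws, higher asymptotics and the exact set of\\ decay rates for the fast diffusion equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the convergence of solutions of the fast diffusion equation to Barenblatt profiles beyond the leading order. Every eigenfunction of the linearized operator gives rise to an exact conservation law of the nonlinear flow. These laws determine an expansion of the solution which goes up to the continuous spectrum and never contains resonant terms. Each eigenvalue below the continuous spectrum is a globally sharp rate for the entropy, which answers a question of Bonforte, Dolbeault, Grillo and V\'azquez. For all exponents but the critical one, we also find every rate at which two solutions can approach each other: these rates are the eigenvalues and the thresholds of the continuous spectrum, and nothing else.
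\end{abstract}

\section{Introduction}

This paper is about nonnegative solutions of the \emph{fast diffusion equation}
\begin{equation}\label{FD}
\partial_\tau u=\nabla\cdot(u^{m-1}\nabla u)\,,\qquad \tau>0\,,\quad y\in\R^d\,,
\end{equation}
with $d\ge1$ and $m<1$. Let $a:=1/(1-m)$. If $m>m_c:=(d-2)/d$, the change of variables
\[
u(\tau,y)=R^{-d}\,v(t,x)\,,\quad R=(1+\tau)^{\frac a{2a-d}}\,,\quad t=\frac{\log R}{2a}\,,\quad x=\frac y{R\sqrt{4a-2d}}
\]
turns \eqref{FD} into
\begin{equation}\label{FP}
\partial_tv=\nabla\cdot(v^{m-1}\nabla v)+2a\,\nabla\cdot(x\,v)\,.
\end{equation}
A similar rescaling leads to the same equation if $m\le m_c$, see \cite{BDGV}. The \emph{Barenblatt profiles} $V_D=(D+|x|^2)^{-a}$ are stationary. By scaling we may assume that the limit of $v$ is
\[
V:=V_1=\rho^{-2a}\,,\qquad \rho(x):=(1+|x|^2)^{1/2}\,.
\]

M. Bonforte, J. Dolbeault, G. Grillo and J.L. V\'azquez proved in \cite{BDGV} that the optimal rate of convergence to $V$ is the spectral gap of the linearized operator. They asked whether the higher eigenvalues are also sharp rates, under moment-like conditions on the initial datum. More generally, one would like to know how much of the linear spectral picture survives in the nonlinear flow. There are three obstacles. Higher eigenfunctions are unbounded in relative error. Products of slow modes could hide a fast mode or resonate with it. Finally, the operator has continuous spectrum, with embedded eigenvalues.

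We shall work with the \emph{relative pressure} $f:=v^{m-1}-V^{m-1}$, for which \eqref{FP} reads
\begin{equation}\label{Pr}
\partial_tf+\cL f=Q(f,f)\,,
\end{equation}
\[
\cL:=-\rho^2\Delta+2a\,x\cdot\nabla\,,\qquad Q(g,h):=\tfrac12(g\,\Delta h+h\,\Delta g)-a\,\nabla g\cdot\nabla h\,.
\]
The natural parameter is
\[
p:=a+1-\tfrac d2\,.
\]
It vanishes at the critical exponent $m_*:=(d-4)/(d-2)$, which exists only for $d\ge3$, and $p>2$ means $m>m_2:=d/(d+2)$. The operator $\cL$ is self-adjoint on $L^2(d\mu)$, where $d\mu:=\rho^{-2p-d}dx$. The scalar product and the norm are denoted by $\ip\cdot\cdot$ and $\|\cdot\|$.

Let $\Pi_\ell$ be the projection onto the \emph{sector} of spherical harmonics of degree $\ell$, with $\ell\in\{0,1\}$ if $d=1$, and let $\Pi_{\ge\ell}:=\mathrm{Id}-\sum_{\ell'<\ell}\Pi_{\ell'}$. Define
\begin{equation}\label{lam}
\lambda(z,\ell):=z\,(2p-z)+\ell\,(\ell+d-2)\,.
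\end{equation}
In the sector $\ell$, the spectrum of $\cL$ consists of the eigenvalues $\lambda_{\ell k}=\lambda(\ell+2k,\ell)$, for integers $k\ge0$ with $\ell+2k<p$, and of the half-line which starts at the \emph{threshold} $\Lambda_\ell:=\lambda(p,\ell)$. The bottom of the continuous spectrum is $\Lambda_0=p^2$. The eigenfunctions for $\lambda_{\ell k}$ are polynomials of degree $\ell+2k$, and together they span the space $\cP$ of polynomials of degree less than $p$.

\section{Main results}

Throughout the paper, $m<1$ and $m\ne m_*$. The assumptions of \cite{BDGV} on the initial datum are:

\smallskip
\noindent{\bf(H1)} \emph{$V_{D_0}\le v_0\le V_{D_1}$ for some $D_0>D_1>0$;}

\noindent{\bf(H2)} \emph{$v_0-V$ is integrable, and its integral is zero if $p>0$.}

\smallskip\noindent For $m>m_2$ we need much less. Our standing assumption is:

\smallskip
\noindent{\bf(H)} \emph{if $m>m_2$, then $0\le v_0\le C\,V$ for some $C$ and $\int(v_0-V)\,dx=0$; if $m\le m_2$, then {\rm(H1)--(H2)} hold.}

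\smallskip\noindent For $m>m_2$ this covers, up to scaling, all nontrivial bounded data with compact support. Two solutions are compared by means of the relative entropy
\[
\cE[v|\tilde v]:=\frac1{m-1}\int_{\R^d}\Big[\frac{v^m-\tilde v^m}m-\tilde v^{m-1}(v-\tilde v)\Big]dx\,,\qquad\cE[v]:=\cE[v|V]\,,
\]
with the usual logarithm if $m=0$. We fix a maximal orthonormal family $\phi_1,\dots,\phi_N$ of eigenfunctions with positive eigenvalues $\lambda_1,\dots,\lambda_N$, each of them lying in a single sector. Embedded eigenvalues are included.

\begin{theorem}[Conservation laws]\label{T1}
Under Assumption {\rm(H)}, the limits
\[
M_i[v_0]:=\lim_{t\to\infty}e^{\lambda_it}\int_{\R^d}\big(v(t,x)^{m-1}-V(x)^{m-1}\big)\,\phi_i(x)\,d\mu\,,\qquad i=1,\dots,N\,,
\]
exist and are finite. Hence $e^{\lambda_it}M_i[v(t,\cdot)]$ does not depend on $t$. These quantities are independent: the values of $(M_1,\dots,M_N)$ on data satisfying {\rm(H1)--(H2)} cover a neighbourhood of $0$ in $\R^N$.
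\end{theorem}

Thus each mode of the pressure decays at least at its own linear rate, whatever slower modes are present. We call the $M_i$ the \emph{nonlinear moments} of $v_0$ and write $\cM[v_0]:=\sum_iM_i\phi_i$. For a multi-index $\gamma\in\mathbb N^N\setminus\{0\}$, let $M^\gamma:=\prod_iM_i^{\gamma_i}$ and $\lambda_\gamma:=\sum_i\gamma_i\lambda_i$.

\begin{theorem}[Expansion up to the continuous spectrum]\label{T2}
Let $m_2<m<1$. There are polynomials $P_\gamma\in\cP$, independent of the solution and given by the recursion \eqref{Rec} below, with the following property. Under Assumption {\rm(H)}, for any $\ell<p$ and $\eps>0$ there is a constant $C$ such that
\begin{equation}\label{Exp}
\Big|\,\Pi_{\ge\ell}\Big(v^{m-1}-V^{m-1}-\sum_{\lambda_\gamma<\Lambda_\ell}M^\gamma\,e^{-\lambda_\gamma t}\,P_\gamma\Big)\Big|\le C\,\rho^p\,e^{-(\Lambda_\ell-\eps)t}\qquad\forall\,t\ge1\,,\ x\in\R^d\,.
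\end{equation}
The norm of the left-hand side in $L^2(d\mu)$ is also $O(e^{-(\Lambda_\ell-\eps)t})$.
\end{theorem}

The case $\ell=0$ is an expansion of the whole solution. Since $e^{\lambda_{01}t}=1+\tau$, it goes up to the order $\tau^{-p^2/(4p-4)}$, and this exponent is unbounded as $m\to1$. The cases $\ell\ge1$ exhibit the embedded eigenvalues. There are values of $m$ for which $\lambda_\gamma$ is an eigenvalue although $|\gamma|\ge2$. Even then \eqref{Exp} contains no power of $t$, that is, no logarithm of $\tau$.

The question of \cite{BDGV} has the following answer.

\begin{corollary}[Globally sharp improved rates]\label{C3}
Assume {\rm(H)} and let $\lambda\in(0,\Lambda_0)$ be an eigenvalue. Then $\cE[v(t,\cdot)]=O(e^{-2\lambda t})$ if and only if $M_i=0$ whenever $\lambda_i<\lambda$. In that case
\[
\lim_{t\to\infty}e^{2\lambda t}\,\cE[v(t,\cdot)]=\frac{a^2}2\sum_{\lambda_i=\lambda}M_i^2\,,
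\]
and this limit is positive for some data satisfying {\rm(H1)--(H2)}.
\end{corollary}

Next we look inside the continuous spectrum. Consider the discrete set
\[
\cR:=\big\{\lambda_{\ell k}:\ 0<\ell+2k<p\big\}\cup\big\{\Lambda_\ell:\ \ell\ge0\big\}\,.
\]

\begin{theorem}[The exact set of rates]\label{T4}
Let $m<1$, $m\ne m_*$. If $v$ and $\tilde v$ are two different solutions satisfying {\rm(H)}, then
\[
\omega:=-\lim_{t\to\infty}\frac1{2t}\log\cE[v(t,\cdot)\,|\,\tilde v(t,\cdot)]
\]
exists and belongs to $\cR$. If both solutions are radial, or if $d=1$, then $\omega\le\Lambda_0$. Conversely, every $\omega\in\cR$ is the rate of a pair of solutions satisfying {\rm(H1)--(H2)}, and one can take $\tilde v=V$ if $\omega\le\Lambda_0$.
\end{theorem}

For the linear flow on $L^2(d\mu)$, every point of the spectrum is a rate. For the heat equation, radial solutions approach the Gaussian at arbitrarily high rates when enough moments agree. By contrast, radial solutions of \eqref{FP} satisfying (H) have only finitely many rates.

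In the radial case the nonlinear moments are part of a continuous family, which determines the solution. Let $\varphi_z(x):={}_2F_1\big(-\frac z2,\frac z2-p;\frac d2;-|x|^2\big)$.

\begin{theorem}[Linearization of the radial flow]\label{T5}
Let $m_2<m<1$. For radial data satisfying {\rm(H)}, the limit
\[
\mathsf M_z[v_0]:=\lim_{t\to\infty}e^{z(2p-z)t}\,\ip{f(t,\cdot)}{\varphi_z}
\]
exists for all $z\in[2,p]$. The map $v_0\mapsto(\mathsf M_z)_{z\in[2,p]}$ is one-to-one and transforms \eqref{FP} into multiplication by $e^{-z(2p-z)t}$. Moreover, unless $v(t,\cdot)$ is a dilate of $V$ for all large $t$, the distance from $f(t,\cdot)$ to $\cP$ in $L^2(d\mu)$ is not $O(e^{-(\Lambda_0+\eps)t})$ for any $\eps>0$.
\end{theorem}

So the order $\Lambda_0$ in Theorem~\ref{T2} is optimal for \emph{every} radial solution other than these explicit ones.

The proofs rest on two observations. The first is a \emph{selection rule}. If two modes grow like $\rho^{j_1}$ and $\rho^{j_2}$ and lie in the sectors $\ell_1$ and $\ell_2$, their interaction grows at most like $\rho^{j_1+j_2-2}$ and lies in the sectors up to $\ell_1+\ell_2$. Because of the form of \eqref{lam}, it decays strictly faster than any eigenmode that it can excite. The second observation is that (H) leaves some room in the weights. This makes the asymptotic spectral density of a solution analytic, so that its support can start only at a threshold.

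\section{A brief historical overview}

Convergence to Barenblatt profiles goes back to A. Friedman and S. Kamin \cite{FK}. J.L. V\'azquez \cite{V} proved that it holds in relative error, and the optimal class of data for this property was found by M. Bonforte and N. Simonov \cite{BS}. Sharp entropy rates were obtained for $m\ge m_1:=(d-1)/d$ by M. Del Pino and J. Dolbeault \cite{DD} and by F. Otto \cite{O}. Smaller exponents were reached in \cite{CV,BBDGV}, and the sharp rate for all $m\ne m_*$ is the result of \cite{BDGV}. At $m=m_*$ the decay is algebraic \cite{BGV}. For $m<m_*$, data which violate (H2) produce a continuum of slower rates \cite{FVWY}, so Theorem~\ref{T4} needs some assumption on the tails.

The spectrum was computed by J. Denzler and R.J. McCann \cite{DM}. Rates improved by adjusting the centre of mass or the scale can be found in \cite{KM,MS,BDGV,DT,BDNS}. The closest work to ours is the memoir of J. Denzler, H. Koch and R.J. McCann \cite{DKM}. For centred solutions they obtained an expansion which is linear in the eigenmodes, at orders limited by $\Lambda_0$ and by $2\lambda_{01}$. The second limit corresponds to $\tau^{-2}$ and is the order at which the nonlinearity enters. We borrow two ideas from them: the equation is uniformly parabolic at the scale $\rho(x)$, and decay in time can be traded against growth in space. The latter is also central in the work of Th. Gallay and C.E. Wayne \cite{GW}.

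For the porous medium equation the spectrum is discrete. Higher asymptotics were obtained by S. Angenent \cite{A} in dimension one, with an expansion that allows for resonant logarithmic terms, and by C. Seis \cite{S} by means of invariant manifolds. The map $\cM$ is an analogue of the normalization map introduced by C. Foias and J.-C. Saut \cite{FS} for the Navier--Stokes equations. Our use of Dirichlet quotients follows \cite{BT,FS}.

\section{The spectrum of $\cL$ and weighted estimates}

Two groups of known results will be used. The first concerns the flow, see \cite{V,BV} for $m>m_2$ and \cite{BBDGV,BDGV} under (H1)--(H2). Under Assumption (H), the solution is unique and continuous in time with values in $L^1_{\rm loc}$. For each $t_0>0$, the ratio $v/V$ lies between two positive constants for $t\ge t_0$, and it tends to $1$ uniformly as $t\to\infty$. Comparison and $L^1$ contraction hold, and $\int(v-V)\,dx$ is conserved.

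The second is the spectral resolution of $\cL$. For a homogeneous harmonic polynomial $Y\ne0$ of degree $\ell$ and $z\in\mathbb C$, let
\[
\varphi_{z,Y}(x):=Y(x)\;{}_2F_1\big(\tfrac{\ell-z}2,\tfrac{\ell+z}2-p;\ell+\tfrac d2;-|x|^2\big)\,.
\]
This function is entire in $z$ and solves $\cL\varphi=\lambda(z,\ell)\,\varphi$. With $|x|=\sinh s$, the operator $\cL-2a\ell$ acts on $Y(x)\,g(s)$ as the Jacobi operator
\[
g\mapsto-g''-\big[(2\ell+d-1)\coth s-(2a+1)\tanh s\big]\,g'\,.
\]
The characteristic exponents at $s=\infty$ are $z-\ell$ and $2p-z-\ell$. Hence, locally uniformly in $z$,
\begin{equation}\label{phi}
|\varphi_{z,Y}|+\rho\,|\nabla\varphi_{z,Y}|\le C_\eps\,\rho^{\,p+|\mathrm{Re}\,z-p|+\eps}\qquad\forall\,\eps>0\,.
\end{equation}
The Plancherel theorem for the Jacobi transform with parameters $(\ell+\frac d2-1,-a-1)$, see \cite[Section~2]{K}, reads as follows. On functions of the form $Y(x)\,g(|x|)$, the map
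\begin{equation}\label{Jac}
h\mapsto\big(\xi\mapsto\ip h{\varphi_{p+i\xi,Y}}\big)
\end{equation}
extends to a partial isometry onto $L^2((0,\infty),d\nu_Y)$, where $\nu_Y$ has a positive density. Its kernel consists of the elements of $\cP$ of this form, and it transforms $\cL$ into multiplication by $\Lambda_\ell+\xi^2$.

For an integer $n\in[0,p)$, let $T_n$ be the orthogonal projection onto the span of the eigenfunctions with $\ell+2k=n$. For real $j\le p$, let $T_{\ge j}:=\mathrm{Id}-\sum_{n<j}T_n$. These projections commute with $\cL$ and $\Pi_\ell$, and $T_{\ge j}$ annihilates the polynomials of degree less than $j$. Since $\lambda(j,\ell)$ increases with $j\le p$ and does not decrease with $\ell$,
\begin{equation}\label{HP}
\cL\ge\lambda(j,\ell)\quad\mbox{on the range of }\Pi_{\ge\ell}T_{\ge j}\,.
\end{equation}
We also record that
\begin{equation}\label{step}
\lambda(\ell,\ell)=2a\ell\,,\qquad\lambda(j,\ell)-\lambda(j,\ell-1)=2\ell+d-3<2a-1\quad\mbox{if }1\le\ell<p\,.
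\end{equation}

Two situations will be treated at the same time, with the help of a parameter $\eta\in(0,1]$.
\begin{itemize}
\item[(a)] \emph{A given solution} satisfying (H). We move the origin of time to an arbitrary $t_0>0$ and set $\eta=1$.
\item[(b)] \emph{Small data.} We fix a finite dimensional normed space $Z\subset C_c^\infty(\R^d)$. For $\eta\le\eta_0$ small and $g\in Z$ of norm at most $2\eta$, we take $f(0,\cdot)=g+c(g)$. Here $c(g)=0$ if $p<0$. If $p>0$, $c(g)$ is the unique constant for which $\int(v_0-V)\,dx=0$; it is continuous in $g$ and $|c(g)|\le\sup|g|$. These data satisfy (H1)--(H2). All constants below are independent of $\eta$ and $g$.
\end{itemize}
For $k=1,2$ and $\omega\ge0$, we write $g\in\cO_k(j,\omega)$ if, for all $\eps>0$ and all multi-indices $\beta$,
\begin{equation}\label{O}
|\partial_x^\beta g(t,x)|\le C_{\beta,\eps}\;\eta^{k-\eps}\,\rho^{\,j+\eps-|\beta|}\,e^{-(\omega-\eps)t}\qquad\forall\,t\ge0\,,\ x\in\R^d\,.
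\end{equation}
Clearly $\cO_2(j,\omega)\subset\cO_1(j,\omega)$ and
\begin{equation}\label{prod}
Q:\ \cO_1(j_1,\omega_1)\times\cO_1(j_2,\omega_2)\to\cO_2(j_1+j_2-2,\omega_1+\omega_2)\,.
\end{equation}
The projection $\Pi_\ell$ is an average over the orthogonal group against a bounded function, so it preserves these classes. If $j<p$, then $T_{\ge j}$ preserves $\cO_k(j,\omega)$, and the elements of this class take values in the domain of $\cL$.

We shall often use the following \emph{interpolation principle}. Assume that $|\partial^\beta g|\le C_\beta\,\rho^{J-|\beta|}e^t$ for some fixed $J$ and all $\beta$. Then \eqref{O} holds as soon as the mean of $|g(t,\cdot)|$ over $B_x:=B(x,\rho(x)/2)$ satisfies the bound with $\beta=0$. Indeed, after rescaling $B_x$ to the unit ball, we have $\|g\|_{C^{|\beta|}}\le C\,\|g\|_{L^1}^{1-\theta}\|g\|_{C^K}^\theta$, where $\theta\to0$ as $K\to\infty$. The mean over $B_x$ is at most $C\rho^i\|g\|_i$, where
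\[
\|g\|_i^2:=\int_{\R^d}g^2\,\rho^{-2i-d}\,dx\,,\qquad\|\cdot\|_p=\|\cdot\|\,.
\]

Let $j_\star:=2$ if $p>2$, $j_\star:=0$ if $0<p\le2$ and $j_\star:=2p$ if $p<0$. In all cases $j_\star<p$. This is the room in the weights mentioned above.

\begin{lemma}\label{L6}
In both situations, $f\in\cO_1(j_\star,0)$. There is $\delta=\delta(m,d)\in(0,1]$ such that $\|f\|\le C\eta\,e^{-\delta t}$ and
\begin{equation}\label{first}
|\partial^\beta f|\le C_{\beta,\eps}\;\eta^{1-\eps}\rho^{2-|\beta|}e^{-\delta t}\qquad\forall\,t\ge0\,,\ \eps>0\,,\ \beta\,.
\end{equation}
\end{lemma}

\begin{proof}
In situation (b), and also in (a) if $p\le2$, comparison with the profiles $V_D$ gives $|f|\le C\eta$. In all cases, the function $y\mapsto v(t,x_0+\rho(x_0)y)/V(x_0)$ lies between positive constants for $|y|<3/4$, uniformly in $x_0$. It solves \eqref{FP} with $y+x_0/\rho(x_0)$ in place of $x$ in the drift. Parabolic regularity \cite{LSU}, in the interior for (a) and up to the initial time for (b), gives
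\begin{equation}\label{reg}
|\partial^\beta f|\le C_\beta\,\rho^{2-|\beta|}\qquad\forall\,t\ge0\,.
\end{equation}
If $p\le2$, the interpolation principle now shows that $f\in\cO_1(j_\star,0)$. For $p>0$ we use $|f|\le C\eta$, and for $p<0$ we use $\int|f|\,d\mu\le C\int|v-V|\,dx\le C\eta$. If $p>2$, this claim will follow from \eqref{first}.

Let $\sigma(t):=\sup_x(\rho^{-2}|f|+\rho^{-1}|\nabla f|+|D^2f|)$. By interpolation with \eqref{reg}, $\sigma$ is as small as we wish for $t\ge t_1$. Here $t_1$ is large in (a), while $t_1=0$ and $\eta_0$ is small in (b). As $\ip{\cL f}f=\int\rho^2|\nabla f|^2d\mu$, equation \eqref{Pr} gives
\[
\tfrac12\tfrac d{dt}\|f\|^2\le-(1-C\sigma)\,\ip{\cL f}f+C\sigma\,\|f\|^2\,.
\]
If $p<0$, then $\cL\ge p^2$. If $p>0$, then $\cL$ has a gap above the constants, and the identity $\int V\,[(1+\rho^{-2}f)^{-a}-1]\,dx=0$ gives $|\ip f1|\le C\sigma\|f\|$. In both cases $\|f\|\le C\eta\,e^{-3\delta t}$ for some $\delta=\delta(m,d)\in(0,1]$.

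The mean of $|f|$ over $B_x$ is therefore at most $C\eta\,\rho^pe^{-3\delta t}$. If $p\le2$, interpolation with \eqref{reg} proves \eqref{first}. If $p>2$, it proves that $|f|\le C\eta^{1-\eps}e^{-2\delta t}$ on any fixed ball. With $P:=\rho^2+f$, the function $f$ solves the linear equation $\partial_tf=P\Delta f-a\nabla P\cdot\nabla f$, and
\[
(\partial_t-P\Delta+a\nabla P\cdot\nabla)\,(\rho^2e^{-2\delta t})\ge\big[(4p-4-2\delta-C\sigma)\,\rho^2-4a\big]\,e^{-2\delta t}\,.
\]
This is positive outside a fixed ball for $t\ge t_1$. The maximum principle applies there, because $\rho^3e^{Ct}$ is a supersolution for $C$ large. Hence $|f|\le C\eta^{1-\eps}\rho^2e^{-2\delta t}$, and one more interpolation gives \eqref{first}.
\end{proof}

By \eqref{first} and Taylor's formula, any two solutions satisfying (H) are such that
\begin{equation}\label{ent}
\cE[v|\tilde v]=\tfrac{a^2}2\,\|f-\tilde f\|^2\,\big(1+O(e^{-\delta t})\big)\,.
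\end{equation}

\begin{lemma}\label{L7}
Let $j<p$ and $0\le\omega\le\lambda(j,\ell)$. Assume that $g=\Pi_{\ge\ell}\,g\in\cO_1(j,0)$, that $\ip{\cL g}g\ge\omega\|g\|^2$ for all $t$, and that $\partial_tg+\cL g\in\cO_1(j,\omega)$. Then $g\in\cO_1(j,\omega)$.
\end{lemma}

\begin{proof}
For $i\in(j,p]$, write $g=\rho^ih$. Then
\[
\rho^{-i}\cL g=-\rho^2\Delta h+2(a-i)\,x\cdot\nabla h+\big[\lambda(i,0)-i\,(2a+2-i)\,\rho^{-2}\big]h\,.
\]
We multiply by $h\rho^{-d}$ and integrate by parts, using $\nabla\cdot(x\rho^{-d})=d\,\rho^{-d-2}$:
\[
\int g\,\cL g\;\rho^{-2i-d}dx=\int\rho^{2-d}|\nabla h|^2dx+\lambda(i,0)\,\|g\|_i^2-c_i\,\|g\|_{i+1}^2\,,
\]
with $c_i=i(2a+2-i)+d(p-i)$. Since $\rho\ge|x|$ and $h=\Pi_{\ge\ell}h$, the gradient term is at least $\ell(\ell+d-2)\|g\|_i^2$. As $\lambda(i,\ell)\ge\omega$, we obtain
\[
\tfrac12\tfrac d{dt}\|g\|_i^2\le-\omega\,\|g\|_i^2+|c_i|\,\|g\|_{\min\{i+1,p\}}^2+C_\eps\,\eta^{1-\eps}e^{-(\omega-\eps)t}\,\|g\|_i\,.
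\]
For $i=p$ the same inequality holds without the second term, by assumption. Gronwall's lemma gives $\|g\|_i\le C_\eps\eta^{1-\eps}e^{-(\omega-\eps)t}$ for all $\eps>0$, first for $i=p$, then for $i\ge p-1$, and after finitely many steps for all $i\in(j,p]$. We conclude by the interpolation principle.
\end{proof}

\section{A selection rule. The conservation laws}

We write $x\wedge y$ for the minimum of $x$ and $y$. The Laplacian preserves each sector and $2\nabla g\cdot\nabla h=\Delta(gh)-g\Delta h-h\Delta g$. Therefore $Q$ obeys the same rule as a product of spherical harmonics:
\begin{equation}\label{ang}
\Pi_\ell\,Q(\Pi_{\ell_1}g,\Pi_{\ell_2}h)=0\quad\mbox{if }\ell>\ell_1+\ell_2\,.
\end{equation}

We start with the modes of degree one, which exist if $p>1$. Let $j=\max\{1,j_\star\}$ and $g=\Pi_{\ge1}f$. Then $\partial_tg+\cL g=\Pi_{\ge1}Q(f+\Pi_0f,g)$, and $\cL\ge2a=\lambda(1,1)$ on the range of $\Pi_{\ge1}$. If $g\in\cO_1(j,\Omega)$, the right-hand side belongs to $\cO_2(j,\Omega+\delta)$ by \eqref{prod} and \eqref{first}. Lemma~\ref{L7} then gives $g\in\cO_1(j,(\Omega+\delta)\wedge2a)$. Starting from $\Omega=0$, we reach
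\begin{equation}\label{one}
\Pi_{\ge1}f\in\cO_1(j,2a)\,,\qquad\Pi_{\ge1}Q(f,f)\in\cO_2(j,2a+\delta)\,,\qquad j=\max\{1,j_\star\}\,.
\end{equation}

Modes of higher degree exist only if $p>2$. We say that $(j,\ell)$, with $j$ real, is \emph{admissible} if $\max\{2,\ell\}\le j<p$.

\begin{lemma}[Selection rule]\label{L8}
If $(j_1,\ell_1)$, $(j_2,\ell_2)$ and $(j,\ell):=(j_1+j_2-2,\ell_1+\ell_2)$ are admissible, then
\[
\lambda(j_1,\ell_1)+\lambda(j_2,\ell_2)\ge\lambda(j,\ell)+2\,.
\]
\end{lemma}

\begin{proof}
By \eqref{lam},
\[
\lambda(j_1,\ell_1)+\lambda(j_2,\ell_2)-\lambda(j,\ell)=4\,(p-j)+2\,(j_1j_2-\ell_1\ell_2-2)\,,
\]
so it is enough to show that $j_1j_2-\ell_1\ell_2\ge3$. This is clear if $\ell_1=0$. Otherwise, let $e_i:=j_i-\ell_i\ge0$. Then $e_1+e_2=j+2-\ell\ge2$ and $j_1j_2-\ell_1\ell_2=e_1j_2+e_2\ell_1\ge2e_1+e_2\ell_1$. This is at least $4$ if $\ell_1\ge2$. If $\ell_1=1$, then $e_1\ge1$ and it is at least $3$.
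\end{proof}

The rule holds for noninteger degrees, so it applies to remainders as well as to eigenfunctions. For $2\le j<p$, let $I_j$ be the set of pairs of integers $n_1,n_2\in[0,j)$ such that $n_1+n_2-2<j$, and define
\[
Q_j(g,h):=\sum_{(n_1,n_2)\in I_j}Q(T_{n_1}g,T_{n_2}h)\,.
\]
This is a polynomial of degree less than $j$, and $Q_j$ also satisfies \eqref{ang}. The next result is the main estimate of the paper.

\begin{proposition}\label{P9}
Let $p>2$. For every admissible pair $(j,\ell)$,
\[
\Pi_{\ge\ell}T_{\ge j}f\in\cO_1\big(j,\lambda(j,\ell)\big)\,,\qquad\Pi_{\ge\ell}\,(Q-Q_j)(f,f)\in\cO_2\big(j,\lambda(j,\ell)+\delta\big)\,.
\]
\end{proposition}

\begin{proof}
Assume that, for some $\Omega\ge\delta$ and all admissible pairs,
\begin{equation}\label{ind}
\Pi_{\ge\ell}T_{\ge j}f\in\cO_1\big(j,\Omega\wedge\lambda(j,\ell)\big)\,.
\end{equation}
By \eqref{first}, this is true for $\Omega=\delta$. We claim that, for all admissible pairs,
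\begin{equation}\label{claim}
\Pi_{\ge\ell}\,(Q-Q_j)(f,f)\in\cO_2\big(j,(\Omega\wedge\lambda(j,\ell))+\delta\big)\,.
\end{equation}
Since $T_{\ge j}Q_j=0$, the function $(\partial_t+\cL)\,\Pi_{\ge\ell}T_{\ge j}f$ then belongs to the same class. By \eqref{HP} and Lemma~\ref{L7}, \eqref{ind} holds with $\Omega+\delta$ in place of $\Omega$. As $\lambda$ is bounded on admissible pairs, the proposition follows after finitely many steps.

Let us prove \eqref{claim}. By \eqref{ang},
\[
\Pi_{\ge\ell}\,Q(f,f)=\Pi_{\ge\ell}\Big[\,Q(\Pi_{\ge\ell}f,f)+\sum_{\ell_1<\ell}Q(\Pi_{\ell_1}f,\Pi_{\ge\ell-\ell_1}f)\Big]\,,
\]
and similarly for $Q_j$. It is thus enough to estimate $(Q-Q_j)(g_1,g_2)$, where $g_i=\Pi_{\ge\ell_i}g_i$ is an angular projection of $f$ and $\ell_1+\ell_2=\ell$.

We have $\max\{2,\ell_1\}+\max\{2,\ell_2\}\le\max\{2,\ell\}+2\le j+2$. Hence we can choose $j_i\ge\max\{2,\ell_i\}$ with $j_1+j_2=j+2$, and then $j_i\le j$. Let $j(n):=j\wedge(j+2-n)$. We have the identity
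\begin{multline}\label{dec}
(Q-Q_j)(g_1,g_2)=Q(T_{\ge j_1}g_1,T_{\ge j_2}g_2)\\
+\sum_{n<j_1}Q(T_ng_1,T_{\ge j(n)}g_2)+\sum_{n<j_2}Q(T_{\ge j(n)}g_1,T_ng_2)\,.
\end{multline}
To check it, let $\pi_i:=g_i-T_{\ge j_i}g_i$ and write
\[
Q(g_1,g_2)=Q(g_1-\pi_1,g_2-\pi_2)+Q(\pi_1,g_2)+Q(g_1,\pi_2)-Q(\pi_1,\pi_2)\,.
\]
When the right-hand side of \eqref{dec} is subtracted, the second and third terms leave the pairs of $I_j$ with $n_1<j_1$ and with $n_2<j_2$, respectively. Every pair of $I_j$ has one of these two properties, and the last term removes the double count of those which have both.

We now estimate the terms of \eqref{dec}; the two sums are symmetric. Notice that $T_ng_1=0$ if $n<\ell_1$, and that $(j(n),\ell_2)$ is admissible for $n<j_1$, because $j_2\le j(n)\le j$.

\emph{The first term.} By \eqref{ind} and \eqref{prod}, it belongs to $\cO_2(j,\omega)$ with
\[
\omega=\big(\Omega\wedge\lambda(j_1,\ell_1)\big)+\big(\Omega\wedge\lambda(j_2,\ell_2)\big)\,.
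\]
Both minima are at least $\delta$. If one of them equals $\Omega$, then $\omega\ge\Omega+\delta$. Otherwise $\omega\ge\lambda(j,\ell)+2$ by Lemma~\ref{L8}.

\emph{The terms with $n\ge\max\{2,\ell_1\}$.} Here $T_ng_1=T_nT_{\ge n}g_1\in\cO_1(n,\Omega\wedge\lambda(n,\ell_1))$. The same argument applies, with $(n,j+2-n)$ in place of $(j_1,j_2)$.

\emph{The term $n=1$.} It occurs only if $\ell_2\ge\ell-1$, and $T_1g_1\in\cO_1(1,2a)$ by \eqref{one}. Its rate is $2a+(\Omega\wedge\lambda(j,\ell_2))$, which is at least $(\Omega\wedge\lambda(j,\ell))+1$ by \eqref{step}.

\emph{The term $n=0$.} It occurs only if $\ell_2=\ell$, and $T_0g_1\in\cO_1(0,\delta)$. Its rate is $(\Omega\wedge\lambda(j,\ell))+\delta$.

In the last two cases the weight is smaller than $j$. This proves \eqref{claim}.
\end{proof}

Let $\phi_i$ have degree $n$ and lie in the sector $\ell$. If $n\ge2$, it is orthogonal to $Q_n(f,f)$ and we apply Proposition~\ref{P9} to $(n,\ell)$. If $n=1$, we use \eqref{one}. In both cases
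\[
\Big|\frac d{dt}\,e^{\lambda_it}\ip f{\phi_i}\Big|=e^{\lambda_it}\,\big|\ip{Q(f,f)}{\phi_i}\big|\le C\,\eta^{3/2}e^{-\delta t/2}\,.
\]
Hence $M_i$ exists, and
\begin{equation}\label{Mi}
\big|\,M_i-e^{\lambda_it}\ip{f(t,\cdot)}{\phi_i}\big|\le C\,\eta^{3/2}e^{-\delta t/2}\qquad\forall\,t\ge0\,.
\end{equation}
The next lemma, applied with the trivial group, completes the proof of Theorem~\ref{T1}.

\begin{lemma}\label{L10}
Let $\Gamma$ be a closed group of orthogonal transformations and let $\psi_0\notin\cP$ be a smooth $\Gamma$-invariant function. There is a space $Z$ of $\Gamma$-invariant functions with the following property. For $\eta$ small and any $\Gamma$-invariant $\Phi\in\mathrm{span}(\phi_i)$ with $\|\Phi\|\le\eta$, some datum of type {\rm(b)} satisfies $\cM[v_0]=\Phi$ and $\ip g{\psi_0}=\eta$.
\end{lemma}

\begin{proof}
Let $\psi_1,\dots,\psi_K$ be an orthonormal basis of the $\Gamma$-invariant part of $\mathrm{span}(\phi_i)$. As $\psi_0,\dots,\psi_K$ are linearly independent, there are $g_0,\dots,g_K\in C_c^\infty(\R^d)$ with $\ip{g_i}{\psi_k}=1$ if $i=k$ and $0$ otherwise. By averaging, we may take them $\Gamma$-invariant. Let $Z$ be their span, with the maximum norm on coefficients.

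For $y\in[-2\eta,2\eta]^K$, take $g=\eta\,g_0+\sum_{i\ge1}y_ig_i$. The solution and $\cM[v_0]$ are $\Gamma$-invariant. Let $\Psi(y)$ and $y_*$ be the coordinates of $\cM[v_0]$ and $\Phi$ in the basis $(\psi_k)_{k\ge1}$. For fixed $t$, $\ip f{\phi_i}$ is continuous in $y$, by $L^1$ contraction and the uniform bound $f\in\cO_1(j_\star,0)$. By \eqref{Mi}, $\Psi$ is continuous and $|\Psi(y)-y|\le C\eta^{3/2}$. For $\eta$ small, $y\mapsto y_*+y-\Psi(y)$ maps the cube into itself, and Brouwer's theorem gives a point where $\Psi(y)=y_*$.
\end{proof}

\section{Absence of resonances}

This section contains the proof of Theorem~\ref{T2}. Take $j<p$ larger than all integers less than $p$, and such that $\lambda(j,0)+\delta>\Lambda_0$. The form $q:=Q_j$ and the projection $F:=f-T_{\ge j}f$ of $f$ onto $\cP$ do not depend on this choice. By Proposition~\ref{P9}, $F$ solves a finite dimensional system up to a small error:
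\begin{equation}\label{ODE}
F'+\cL F=q(F,F)+r\,,\qquad\Pi_\ell\,r=O(e^{-\Lambda_\ell t})\quad\forall\,\ell<p\,.
\end{equation}

\begin{lemma}\label{L11}
If $\phi$ and $\phi'$ are eigenfunctions with eigenvalues $\lambda,\lambda'\ge0$, then $q(\phi,\phi')$ is a combination of eigenfunctions with eigenvalues strictly less than $\lambda+\lambda'$.
\end{lemma}

\begin{proof}
By bilinearity, we may assume that $\phi$ and $\phi'$ have degrees $n_1\le n_2$ and lie in the sectors $\ell_1$ and $\ell_2$. If $q(\phi,\phi')$ has a component of degree $n$ in the sector $\ell$, then $\ell\le n\le n_1+n_2-2<p$ and $\ell\le\ell_1+\ell_2$. If $n_1=0$, then $n<n_2$ and $\ell\le\ell_2$, so $\lambda(n,\ell)<\lambda'$. If $n_1=1$, then $n<n_2$ and $\ell\le\ell_2+1$, so $\lambda(n,\ell)<\lambda'+2a=\lambda'+\lambda$ by \eqref{step}. If $n_1\ge2$, we lower $\ell_1$ and $\ell_2$ until their sum is $\ell$, and conclude by Lemma~\ref{L8} and the monotonicity of \eqref{lam}.
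\end{proof}

Let $P_\gamma:=\phi_i$ if $\gamma$ is the $i$-th unit vector. For $|\gamma|\ge2$, define $P_\gamma$ by
\begin{equation}\label{Rec}
(\cL-\lambda_\gamma)\,P_\gamma=\sum_{\gamma'+\gamma''=\gamma,\ \gamma',\gamma''\ne0}q(P_{\gamma'},P_{\gamma''})\,.
\end{equation}
By induction and Lemma~\ref{L11}, the right-hand side lies in the span of the eigenfunctions with eigenvalues strictly less than $\lambda_\gamma$. We take for $P_\gamma$ the unique solution in this span. This is the reason why no power of $t$ appears.

For $K$ large, $F_K:=\sum_{|\gamma|\le K}M^\gamma e^{-\lambda_\gamma t}P_\gamma$ also solves a system of the form \eqref{ODE}. Both $e^{t\cL}F$ and $e^{t\cL}F_K$ tend to $\cM[v_0]$: the first by Theorem~\ref{T1} and Lemma~\ref{L6}, the second by the choice of $P_\gamma$. Hence $G:=F-F_K$ and $H:=F+F_K$ satisfy
\[
\Pi_\ell\big(G'+\cL G-q(H,G)\big)=O(e^{-\Lambda_\ell t})\,,\qquad e^{t\cL}G\to0\,.
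\]
Moreover $\Pi_\ell H=O(e^{-\max\{\delta,2a\ell\}t})$, because $\cL\ge2a\ell$ on $\Pi_\ell\cP$.

Assume that $\Pi_\ell G=O(e^{-(\Omega\wedge\Lambda_\ell)t})$ for all $\ell<p$, which is true for $\Omega=0$. The term $q(\Pi_{\ell_1}H,\Pi_{\ell_2}G)$ contributes to the sector $\ell$ only if $\ell\le\ell_1+\ell_2$, and then $\Lambda_\ell\le\Lambda_{\ell_2}+2a\ell_1$ by \eqref{step}. Therefore $\Pi_\ell(G'+\cL G)=O(e^{-\omega t})$ with $\omega=(\Omega+\delta)\wedge\Lambda_\ell$.

Let $b$ be the coefficient of $G$ on an eigenfunction of this sector, with eigenvalue $\lambda$. Then $b'+\lambda b=O(e^{-\omega t})$ and $e^{\lambda t}b\to0$. It follows that $b=O(e^{-\omega t})$: this is immediate if $\omega\le\lambda$, and otherwise we integrate from $t$ to $\infty$. So $\Omega$ can be replaced by $\Omega+\delta$. After finitely many steps, $\Pi_\ell G=O(e^{-\Lambda_\ell t})$ for all $\ell<p$.

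Finally, $\Pi_{\ge\ell}(f-F)\in\cO_1(j,\lambda(j,\ell))$ by Proposition~\ref{P9}, and $\lambda(j,\ell)\to\Lambda_\ell$ as $j\uparrow p$. The terms of $F_K$ with $\lambda_\gamma\ge\Lambda_\ell$ go into the remainder. Theorem~\ref{T2} is proved.\qed

\section{Rates and the continuous spectrum}

We come back to the whole range $m<1$, $m\ne m_*$.

\begin{proposition}\label{P12}
Let $v\ne\tilde v$ satisfy {\rm(H)} and let $w:=f-\tilde f$. Then $\omega:=-\lim_{t\to\infty}t^{-1}\log\|w\|$ exists in $(0,\infty)$, and one of the following holds.
\begin{itemize}
\item[\rm(A)] $\omega$ is an eigenvalue, and $e^{\omega t}w$ converges in $L^2(d\mu)$ to $\sum_{\lambda_i=\omega}(M_i[v_0]-M_i[\tilde v_0])\,\phi_i\ne0$.
\item[\rm(B)] $\omega=\Lambda_\ell$ for some $\ell$. For some $Y$ of degree $\ell$, the limit $W(z):=\lim_{t\to\infty}e^{\lambda(z,\ell)t}\ip w{\varphi_{z,Y}}$ is holomorphic and not identically zero near $z=p$. In particular $\Pi_\ell w\not\equiv0$.
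\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the rate exists.} We are in situation (a), with $t_0$ chosen so that $w(0,\cdot)\ne0$. We have
\begin{equation}\label{w}
\partial_tw+\cL w=h\,,\qquad h:=Q(f+\tilde f,w)\,.
\end{equation}
Explicitly, $h=f\Delta w+w\Delta\tilde f-a\nabla(f+\tilde f)\cdot\nabla w$. With $P=\rho^2+f$, consider the symmetric operator $A_tw:=-\rho^{2a+2}\,\nabla\cdot(\rho^{-2a-2}P\,\nabla w)$. It contains all second order terms of \eqref{w}, and \eqref{first} gives
\[
\partial_tw+A_tw=r\,,\qquad|r|\le Ce^{-\delta t}(|w|+\rho|\nabla w|)\,,\qquad|\partial_tP|\le Ce^{-\delta t}P\,.
\]
As long as $w\ne0$, the quotient $\mathcal N:=\|w\|^{-2}\int P|\nabla w|^2d\mu$ satisfies
\begin{align*}
\|w\|^2\,\mathcal N'&=\int\partial_tP\,|\nabla w|^2d\mu-2\,\|(A_t-\mathcal N)w\|^2+2\,\ip{(A_t-\mathcal N)w}r\\
&\le Ce^{-\delta t}(1+\mathcal N)\,\|w\|^2\,.
\end{align*}
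So $\log(1+\mathcal N)+C\delta^{-1}e^{-\delta t}$ is nonincreasing, $\mathcal N$ is bounded, and $\frac d{dt}\log\|w\|=-\mathcal N+O(e^{-\delta t})$. Hence $w(t,\cdot)$ is never zero, and $\mathcal N$ has a finite limit, which is $\omega$. By Lemma~\ref{L6}, $\omega\ge\delta$.

\emph{Step 2: an asymptotic state.} For every $\eps>0$, the mean of $|w|$ over $B_x$ is bounded both by $C\rho^{j_\star+\eps}e^{\eps t}$ and by $C\rho^pe^{-(\omega-\eps)t}$. Therefore
\begin{equation}\label{room}
w\in\cO_1\big(p-\theta(p-j_\star),(1-\theta)\,\omega\big)\qquad\forall\,\theta\in(0,1)\,.
\end{equation}
Taking $\theta$ small, we find $j<p$ such that $h\in\cO_2(j,\omega+\frac\delta2)$. Choose $\omega'\in(\omega,\omega+\frac\delta2)$ with $(\omega,\omega']\cap\cR=\emptyset$, and let $E$ be the spectral projection of $\cL$ on $[0,\omega']$. The integral in
\[
w_\infty:=Ew(0)+\int_0^\infty e^{t\cL}E\,h(t)\,dt
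\]
converges in $L^2(d\mu)$. Duhamel's formula, used from infinity for $Ew$ and from $0$ for $w-Ew$, gives
\[
\|w(t)-e^{-t\cL}w_\infty\|\le Ce^{-\omega't}\,.
\]
By Step 1, $w_\infty$ is not zero and its spectral support lies in $[\omega,\omega']$. If $w_\infty\in\cP$, it is an eigenfunction with eigenvalue $\omega$, and (A) holds.

\emph{Step 3: analyticity.} If $w_\infty\notin\cP$, its transform \eqref{Jac} is nonzero for some $Y$, of degree $\ell$. Then $\Lambda_\ell<\omega'$, so $\Lambda_\ell\le\omega$. On the segment $\{p+i\xi:\ 0\le\xi\le(\omega'-\Lambda_\ell)^{1/2}\}$, this transform equals almost everywhere
\[
\ip{w(0)}{\varphi_{z,Y}}+\int_0^\infty e^{\lambda(z,\ell)t}\,\ip{h(t)}{\varphi_{z,Y}}\,dt\,.
\]
By \eqref{phi}, this expression is holomorphic in a connected neighbourhood of the segment, on which $|\mathrm{Re}\,z-p|<p-j$ and $\mathrm{Re}\,\lambda(z,\ell)<\omega+\frac\delta2$. By \eqref{w} it equals $W(z)$ there. If $\Lambda_\ell<\omega$, the support property shows that $W(p+i\xi)=0$ for $0<\xi<(\omega-\Lambda_\ell)^{1/2}$. Then $W\equiv0$, a contradiction. Hence (B) holds.
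\end{proof}

Together with \eqref{ent}, this proves that $\omega\in\cR$ in Theorem~\ref{T4}. If $w$ is radial, or if $d=1$, the only threshold involved is $\Lambda_0$ and all eigenvalues involved lie below it. So $\omega\le\Lambda_0$ in these cases.

\section{Sharpness}

\begin{proof}[Proof of Corollary~\ref{C3}]
The conditions on $M_i$ are necessary by \eqref{ent}. Assume that they hold and that $v\ne V$, and apply Proposition~\ref{P12} with $\tilde v=V$. If $\omega\le\lambda$, then $\omega<\Lambda_0$ and (A) holds. This forces $\omega=\lambda$ and gives the limit. If $\omega>\lambda$, both sides of the formula vanish. By Lemma~\ref{L10}, there are data for which $\cM[v_0]$ is a nonzero eigenfunction with eigenvalue $\lambda$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{T4}]
The eigenvalues below $\Lambda_0$, which include all radial ones, have just been treated. For $\Lambda_0$, Lemma~\ref{L10} with the full orthogonal group gives a radial datum $v_0\ne V$ with $\cM[v_0]=0$. Case (A) is excluded for the pair $(v,V)$, so its rate is $\Lambda_0$.

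Now let $\ell\ge1$. If $d\ge2$, let $Y:=\mathrm{Re}\,(x_1+ix_2)^\ell$ and let $S$ be the rotation of angle $\pi/\ell$ in the $(x_1,x_2)$ plane. If $d=1$, let $Y:=x$ and $Sx:=-x$. Then $Y\circ S=-Y$, and no nonzero spherical harmonic of degree less than $\ell$ has this property. We apply Lemma~\ref{L10} with the group generated by $S^2$ and $\psi_0=\varphi_{p,Y}$, and we take $\tilde v(t,x):=v(t,Sx)$. Then $w\circ S=-w$, so that $w=\Pi_{\ge\ell}\,w$ for all times.

To obtain an eigenvalue $\lambda_{\ell k}$, let $\Phi$ be a small nonzero multiple of $\varphi_{\ell+2k,Y}$. Then $\cM[v_0]-\cM[\tilde v_0]=2\Phi$, and therefore $\omega\le\lambda_{\ell k}<\Lambda_\ell$. This excludes (B), and (A) gives $\omega=\lambda_{\ell k}$.

To obtain $\Lambda_\ell$, let $\Phi=0$. Now (A) is excluded and $\omega\ge\Lambda_\ell$. Fix $j\in[j_\star,p)$ larger than the degrees of all elements of $\cP$, and such that $\lambda(j,\ell)+\delta>\Lambda_\ell$. Assume that $w\in\cO_1(j,\Omega)$, as is the case for $\Omega=0$. In \eqref{w} we then have $h\in\cO_2(j,\Omega+\delta)$, and Lemma~\ref{L7} gives $T_{\ge j}w\in\cO_1(j,(\Omega+\delta)\wedge\lambda(j,\ell))$. Each coefficient $b=\ip w{\phi_i}$ satisfies
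\[
b'+\lambda_ib=\ip h{\phi_i}\,,\qquad b(0)=O(\eta)\,,\qquad e^{\lambda_it}b\to0\,.
\]
We integrate from $0$ if $\Omega+\delta\le\lambda_i$ and from infinity otherwise, and get $|b|\le C_\eps\eta^{1-\eps}e^{-(\Omega+\delta-\eps)t}$. After finitely many steps, $w\in\cO_1(j,\lambda(j,\ell))$ and $h\in\cO_2(j,\lambda(j,\ell)+\delta)$. Consequently
\[
\lim_{t\to\infty}e^{\Lambda_\ell t}\ip w{\psi_0}=\ip{w(0)}{\psi_0}+\int_0^\infty e^{\Lambda_\ell t}\ip h{\psi_0}\,dt=2\eta+O(\eta^{3/2})\,,
\]
which is not zero for $\eta$ small. If we had $\omega>\Lambda_\ell$, this limit would vanish by \eqref{room} and \eqref{phi}. Hence $\omega=\Lambda_\ell$.
\end{proof}

\section{The radial case}

We now prove Theorem~\ref{T5}; notice that $\varphi_z=\varphi_{z,1}$. Let
\[
\mathcal D:=\big\{z\in\mathbb C:\ |\mathrm{Re}\,z-p|<p-2\,,\ (\mathrm{Im}\,z)^2<\delta/2\big\}\,.
\]
For $z\in\mathcal D$, the number $j_z:=p-|\mathrm{Re}\,z-p|$ lies in $(2,p]$, and $\mathrm{Re}\,\lambda(z,0)=\lambda(j_z,0)+(\mathrm{Im}\,z)^2$. We can thus choose $j\in[2,j_z)$, locally independent of $z$, such that $\lambda(j,0)+\delta>\mathrm{Re}\,\lambda(z,0)$. By \eqref{phi} and an integration by parts, $\varphi_z$ is orthogonal to the radial eigenfunctions of degree less than $j$. Hence
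\[
\frac d{dt}\,e^{\lambda(z,0)t}\ip f{\varphi_z}=e^{\lambda(z,0)t}\,\ip{(Q-Q_j)(f,f)}{\varphi_z}\,,
\]
and this decays exponentially by Proposition~\ref{P9}. So $\mathsf M_z$ exists and is holomorphic on $\mathcal D$. The value $\mathsf M_2$ exists by Theorem~\ref{T1}. Up to normalization, the numbers $\mathsf M_{2k}$ with $2\le2k<p$ are the radial nonlinear moments. The relation $\mathsf M_z[v(t,\cdot)]=e^{-z(2p-z)t}\,\mathsf M_z[v_0]$ follows from the definition.

If two radial solutions have the same $\mathsf M_z$ on $[2,p]$, they also have the same $\mathsf M_z$ on $\mathcal D$. Both cases of Proposition~\ref{P12} are then excluded, so the solutions coincide.

Finally, assume that $\|T_{\ge p}f\|=O(e^{-(\Lambda_0+\eps)t})$. By the Plancherel theorem, $\mathsf M_{p+i\xi}=0$ for small $\xi>0$, and so $\mathsf M_z=0$ on $(2,p]$. For any $c\in\R$, the formula
\[
\tilde v^{m-1}=A^{-\frac d{2a-d}}+A\,|x|^2\,,\qquad A(t)=\big(1-c\,e^{-\lambda_{01}t}\big)^{-1}\,,
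\]
defines for large $t$ a solution made of mass preserving dilates of $V$. Its pressure is quadratic, so its $\mathsf M_z$ vanish on $(2,p]$, while its $\mathsf M_2$ is a fixed nonzero multiple of $c$. We choose $c$ to match $\mathsf M_2[v_0]$. Injectivity, applied from a large time on, gives $v=\tilde v$.\qed

\section{Moment conditions and open questions}

The nonlinear moments of Corollary~\ref{C3} cannot be replaced by ordinary ones. Let $m>m_2$ and $\Theta(t):=\int|x|^2(v-V)\,dx$. An integration by parts in \eqref{FP} gives the known identity (see \cite{DT,BDNS})
\[
\Theta'+\lambda_{01}\Theta=-\tfrac{2d}a\,\cE[v]\,.
\]
If $\Theta(0)=0$ and $v_0\ne V$, then $e^{\lambda_{01}t}\Theta$ is negative and nonincreasing for $t>0$. Since $|\Theta|\le C\|f\|$ for large $t$, we get $\cE[v(t,\cdot)]\ge c\,e^{-2\lambda_{01}t}$ with $c>0$. Making $v_0-V$ orthogonal in $L^2(dx)$ to the first eigenfunctions, including the radial quadratic one, therefore never gives a rate better than $\lambda_{01}$.

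For eigenvalues above $\Lambda_0$, moment conditions do not give the corresponding rate for $\cE[v]$. We have found radial data $v_0\ne V$ for which all $M_i$ vanish. Any finite number of homogeneous linear conditions on $v_0-V$ can also be met by such radial data. In both cases the rate is at most $\Lambda_0$, by Theorem~\ref{T4}.

Two questions are left open. First, the elements of $\cR$ above $\Lambda_0$ have been realized by pairs of solutions, and we do not know exactly which of them occur with $\tilde v=V$. Some do: a translate of $V$ converges with the rate $\lambda_{10}$, which exceeds $\Lambda_0$ if $d\ge3$ and $m$ is slightly above $m_2$. It would be interesting to know whether the solutions with quadratic pressure are the only ones that converge to $V$ at a rate larger than $\Lambda_0$. Second, our method does not cover $m=m_*$, where (H1)--(H2) leave no room in the weights.

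\section*{Appendix. A table of correspondence}

In the notation of \cite{BDGV}, we have $\alpha=-a$, $\cL_{\alpha,d}=\cL$, $d\mu_{\alpha-1}=d\mu$ and $\lambda^{\rm cont}_{\alpha,d}=\Lambda_0$. For $d\ge3$ the special exponents are as foll:
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{r|cccccc}\hline
$m=$&$-\infty$&$m_*$&$m_c$&$m_2$&$m_1$&$1$\\\hline
$a=$&$0$&$\frac{d-2}2$&$\frac d2$&$\frac{d+2}2$&$d$&$\infty$\\\hline
$p=$&$1-\frac d2$&$0$&$1$&$2$&$1+\frac d2$&$\infty$\\\hline
\end{tabular}
\end{center}

\end{document}
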